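\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
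\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\ol}{\overline}
\numberwithin{equation}{section}

\begin{document}
\title[On Sharifi's conjecture for $\GL_3$]{On Sharifi's conjecture for $\GL_3$ and the finiteness of Tate--Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fukaya, Kato and Sharifi proposed that modular symbols for $\GL_3$ over $\Q$, taken modulo an Eisenstein ideal, should describe the second Galois cohomology of modular forms. We prove the surjectivity part of this proposal in every weight, at non-Eisenstein maximal ideals, for primes that do not divide the level and exceed an explicit bound depending on the weight and twist. We deduce that for every newform of weight $\kappa\geq2$ and every integer $n\geq\kappa+1$, the Bloch--Kato Tate--Shafarevich group of the $n$th Tate twist is finite.
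\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the rank three case of Sharifi's program and its consequences for Selmer groups. We first fix notation. Let $N\geq4$ and $k,j\geq0$ be integers, put $w=k+2j$, and let $p\geq w+5$ be a prime not dividing $N$. Let $Y=Y_1(N)$ be the modular curve over $\Q$, with universal elliptic curve $\cE$ and point $P$ of order $N$, and put $\cH=T_p\cE$. Let $V$ be the non-Eisenstein part of $H^1(\ol Y,\Sym^k\cH)$. This is the sum of its localizations at the maximal ideals of the Hecke algebra with absolutely irreducible residual representation. We study the tame kernel
$$
\Sha:=\ker\Big(H^2(\Z[\tfrac1{Np}],V(3+j))\to\bigoplus_{q|Np}H^2(\Q_q,V(3+j))\Big).
$$

In rank two, Sharifi's map sends a Manin symbol $[u_1:u_2]$ to the cup product of the cyclotomic units $1-\zeta_N^{u_1}$ and $1-\zeta_N^{u_2}$. Its surjectivity onto the plus part of $K_2(\Z[\mu_N])\otimes\Z_p$ was conjectured by McCallum--Sharifi \cite{MS} and Sharifi \cite{Sh}. Results in this direction are due to Fukaya--Kato \cite{FK}, Ohta \cite{Oh} and, for exceptional characters, Shih--Wang \cite{SW}; see \cite{Sh2} for a recent survey.

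Fukaya--Kato--Sharifi \cite{FKS} asked whether the same picture holds one rank higher, with Siegel units $g(uP)$ in place of cyclotomic units. Let $\cM$ be the group of modular symbols of level $\Gamma_1(N)\subset\GL_3(\Z)$, and let $\cS$ be its cuspidal subgroup. For $w=0$ the map in question is
$$
\varpi:\cM\to H^2(\Z[\tfrac1{Np}],V(3+j)),\qquad [u_1:u_2:u_3]\mapsto g(u_1P)\cup g(u_2P)\cup g(u_3P).
$$
For $w>0$ one takes modular symbols with coefficients and replaces Siegel units by Beilinson's Eisenstein classes (Section~\ref{sec:2}). At a fixed level, the surjectivity part of their question takes the following form.

\begin{conj}\label{conj}
The group $\varpi(\cS)$ contains $\Sha$.
\end{conj}

Cocycles of this kind have been constructed in \cite{Go,Br,SV,BCG,Xu}. We know of no earlier result on the size of their image in rank three. The source $\cM$ has Hecke operators $T_{q,1},T_{q,2},T_{q,3}$, and the target has operators $T_q,S_q$, for primes $q\nmid Np$. Our first main result is the following.

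\begin{thm}\label{A}
Assume that $p\nmid N$ and $p\geq w+5$.
\begin{enumerate}
\item Conjecture~\ref{conj} is true. In particular, every element of $\Sha$ is a linear combination of cup products of three Eisenstein classes of level $N$.
\item Let $t$ be a polynomial over $\Z_p$ in the $T_{q,i}$ which annihilates $\cS$. Then $\Sha$ is annihilated by the operator $t^{\mathrm{Eis}}$ obtained by substituting
$$
T_{q,1}\mapsto T_q+q^2,\qquad T_{q,2}\mapsto qT_q+S_q,\qquad T_{q,3}\mapsto S_q .
$$
\end{enumerate}
\end{thm}

The group $\cS$ comes from a finitely generated module that does not depend on $p$. Hence Theorem~\ref{A} controls all large primes at once, and this gives our second main result. For a newform $f$ and a prime $\lambda|p$ of its Hecke field, let $T_\lambda$ be a stable lattice in the cohomological $\lambda$-adic realization of $f$. Put $T_\lambda^\vee=\Hom(T_\lambda,\Q_p/\Z_p)$.

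\begin{thm}\label{B}
Let $f$ be a newform of weight $\kappa\geq2$ and level $N_f$, and let $n\geq\kappa+1$. For all but finitely many $\lambda$,
$$
H^2(\Z[\tfrac1{N_fp}],T_\lambda(n))=0\qquad\text{and}\qquad H^1_f(\Q,T_\lambda^\vee(1-n))=0 .
$$
Consequently, the Bloch--Kato Tate--Shafarevich groups of the $n$th twist of the motive of $f$, and of its Tate dual, are finite.
\end{thm}

For example, if $E$ is any elliptic curve over $\Q$ and $n\geq3$, then the Selmer group of $E[p^\infty](1-n)$ is zero for almost all $p$.

The finiteness of these groups is part of the Tamagawa number conjecture \cite{BK}. Kato \cite{Ka} proved it for critical twists with non-zero $L$-value. For non-critical twists, his Euler system bounds the Selmer group by the index of a zeta element in $p$-adic cohomology, and no method was known to control that index as $p$ varies. As far as we know, Theorem~\ref{B} is new even for a single non-CM elliptic curve. It is a $\GL_2$ counterpart of the theorems of Kurihara \cite{Ku} and Soul\'e \cite{So}, who used the homology of arithmetic groups to prove that eigenspaces of cyclotomic class groups vanish for large $p$.

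The proof of Theorem~\ref{A} has three steps.
\begin{enumerate}
\item Suitable traces of triple products of Eisenstein classes, from any level prime to $p$, are values of $\varpi$ on cuspidal symbols (Proposition~\ref{descent}).
\item For well-chosen Dirichlet characters, the cup product of a cyclotomic unit and a Beilinson--Kato class is such a trace, and the Beilinson--Kato class is residually non-zero (Propositions~\ref{units} and \ref{kato}).
\item These cup products generate $\Sha$ (Theorem~\ref{gen}). We use Kolyvagin's derivative and Chebotarev's theorem in a Heisenberg extension. No large image hypothesis is needed.
\end{enumerate}

\begin{remark}
We prove nothing about the injectivity of $\varpi$ modulo the Eisenstein ideal. We also do not treat Eisenstein maximal ideals for $\GL_2$, or levels divisible by $p$, where Siegel units are not $p$-integral. In particular, the towers of $p$-power level considered in \cite{FKS} are not covered.
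\end{remark}

\subsection{Outline}
Section~\ref{sec:2} constructs $\varpi$ and carries out the first step. Section~\ref{sec:3} contains the second step. Theorem~\ref{A} is proved in Section~\ref{sec:4}, and Theorem~\ref{B} in Section~\ref{sec:5}.

\section{Sharifi's map for $\GL_3$}\label{sec:2}

The goal of this section is to construct $\varpi$ and to produce many elements of $\varpi(\cS)$.

\subsection{Eisenstein classes}
By a \emph{curve} we mean a finite \'etale cover $D$ of $Y$ whose components are quotients of full modular curves $Y(n)$ with $p\nmid n$. Unless otherwise stated, torsion sections and isogenies have order and degree prime to $p$.

We write $H^i(D,\cdot)$ and $H^i(\Q,\cdot)$ for the direct limit of the \'etale cohomology over $\Z[1/\Omega]$, as $\Omega$ runs over finite sets of primes containing those dividing $Np$. For $q\notin\Omega$, Frobenius has no invariants on $V(2+j)$, by weights. So the localization sequence reads
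$$
0\to H^2(\Z[\tfrac1\Omega],V(3+j))\to H^2(\Z[\tfrac1{\Omega q}],V(3+j))\to H^2(\Q_q,V(3+j)).
$$
Thus nothing is lost in the limit, and $\Sha$ does not change when more primes are inverted.

Units are written additively and identified with their Kummer classes. The class of an integer $m$ is $\{m\}$. The Hochschild--Serre spectral sequence gives maps $H^i(D,\mathscr F)\to H^{i-1}(\Q,H^1(\ol D,\mathscr F))$, and we call the classes in the kernel \emph{constant}. When $D=Y$ and $\mathscr F$ is a twist of $\Sym^k\cH$, we write $\pr$ for this map followed by projection to $V$. No non-zero subquotient of $V$ has abelian Galois action. Therefore:
\begin{equation}\label{const}
\text{$\pr$ kills the trace to $Y$ of (constant class)${}\cup{}$(class of degree one).}
\end{equation}

\begin{lemma}\label{inertia}
Let $a\geq0$ and $2\leq i\leq p-2-a$. Then $H=H^1(\ol D,\Sym^a\cH)(i)$ is torsion-free, and no non-zero $G_{\Q_p}$-subquotient of $H/p$ is unramified. In particular $H^1(\Q,H)$ is torsion-free.
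\end{lemma}

\begin{proof}
The first claim holds because $H^0(\ol D,\Sym^a\cH/p)=0$ for $a>0$. The constituents of $H/p$ come from eigenforms of weight $a+2$ and level prime to $p$. By the theorems of Deligne and Fontaine \cite[Theorems~2.5, 2.6]{Ed}, tame inertia acts by $\omega^{i-1}$, by $\omega^{a+i}$, or by a level two character with digits $i-1$ and $a+i$. Here $\omega$ is the Teichm\"uller character. All of these are non-trivial.
\end{proof}

We recall Eisenstein classes from \cite[\S1]{Ka} and \cite{Ki}. Let $E$ be an elliptic curve over $D$. A non-zero torsion section $x$ has a Siegel unit $g(x)=g(-x)\in\cO(D)^\times\otimes\Z_p$, and we put $g(0)=0$. To a degree zero combination $\mathfrak d$ of torsion sections is attached a canonical function $f_{\mathfrak d}$ on $E$, taken $\otimes\,\Z_p$. Its divisor is $\sum\mathfrak d(x)(-x)$, and its value at a torsion section $z$ outside the divisor is $\sum\mathfrak d(x)g(x+z)$. These functions are compatible with translations and with norms under all isogenies. Kato's ${}_c\theta$ is an example, and its values are written ${}_cg$.

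For $0\leq a\leq w$ there are classes $\Eis^a(x)\in H^1(D,\Sym^a\cH(1))$, with $\Eis^0=g$, such that for $a>0$
\begin{equation}\label{moment}
\sum_x\mathfrak d(x)\Eis^a(x)=\varprojlim_r\Tr_{E[p^r]/D}\big(f_{p^{-r}\mathfrak d}(t)\otimes t^a/a!\big).
\end{equation}
Here $t$ is the tautological section of $E[p^r]$. The same formula holds for $a=0$ when $\mathfrak d(0)=0$. To define $\Eis^a(x)$, one takes the moment of ${}_c\theta$ and divides by $c^2-c^{-a}$. This factor is a unit if $c$ is a primitive root modulo $p$ and is $1$ modulo the order of $x$. For an isogeny $\varphi:E\to E'$,
\begin{equation}\label{dist}
\varphi_*\sum_{\varphi(y)=x}\Eis^a(y)=\Eis^a(x),\qquad\text{unless $a=0$ and $x=0$.}
\end{equation}
In the excluded case, for $\varphi=[m]$, the left side is $\{m\}$.

For a prime $q$ not dividing $p$ or the level, let $T_q$ be the sum, over the subgroups $C$ of order $q$, of pullback from $E/C$ followed by $\varphi_{C*}^{-1}$ on coefficients. Here $\varphi_C:E\to E/C$ is the quotient map. Define $S_q$ in the same way with $C=E[q]$.

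Let $L$ be a lattice with basis $v=(v_1,\dots,v_d)$, and let $x=\sum x_i\otimes v_i$ be a torsion section of $E\otimes L$. Put
$$
\theta_v(x)=\bigcup_{i=1}^d\Big(\sum_a\Eis^a(x_i)\,v_i^a\Big)\in H^d\big(D,\Sym^{\leq w}(\cH\otimes L)(d)\big).
$$
A \emph{cycle} is a linear combination $\phi$ of connected components of the torsion subschemes of $E\otimes L$. We define $\theta_v(\phi)$ by taking traces to $D$. The next result is due to Goncharov and Brunault \cite{Go,Br} for $w=0$, and the use of the residue theorem is Goncharov's idea.

\begin{prop}\label{three}
For $d=2$, the class $R(x)=\theta_{v_1,v_2}(x)-\theta_{v_1+v_2,v_2}(x)-\theta_{v_1,v_1+v_2}(x)$ is constant.
\end{prop}

\begin{proof}
The coefficient sheaf is a sum of sheaves $\Sym^a\cH(b)$ with $a+2b\leq w$. By Lemma~\ref{inertia}, we may invert $p$ and take $D=Y(n)$. Note that $R(x)$ does not change if $g(0)$ is given any other value, since the new terms cancel in pairs. So the exception in \eqref{dist} may be ignored.

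Let $c\nmid6np$ be a prime, and work over $Y(nc)$ with scalars extended. For a non-trivial character $y$ of $E[c]$, let $f_y$ be the function attached to $\sum y(t)(t)$. It satisfies $f_y(z+t)=y(t)^{-1}f_y(z)$ for $t\in E[c]$, and $f_y(-z)=f_{y^{-1}}(z)$. Suppose that $y$, $y'$ and $yy'$ are non-trivial, and let $x_1,x_2$ be sections of any finite order. The residues of $f_y(z+x_1)\cup f_{y'}(z+x_2)\cup f_{(yy')^{-1}}(z)$ on $E$ add up to zero. After division by $c^2$, this says
$$
f_y(x_1)\cup f_{y'}(x_2)=f_{yy'}(x_1)\cup f_{y'}(x_2-x_1)+f_y(x_1-x_2)\cup f_{yy'}(x_2).
$$
Values at points of $E[c]$ are leading coefficients for an invariant local parameter, which amounts to some choice of $g(0)$.

Apply this identity to $x_i+t_i$, where $(t_1,t_2)$ is the tautological section of $E[p^r]^2$ and $p^r\equiv1\bmod nc$. Multiply by the truncation of $\exp(t_1v_1+t_2v_2)$, take the trace, and let $r\to\infty$. By \eqref{moment},
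$$
\sum_{s\in E[c]^2}y(s_1)y'(s_2)R(x+s)=0 .
$$
Now sum over all linearly independent pairs $(y,y')$. The sum of $y(s_1)y'(s_2)$ is the function $c^4\,1_{\{0\}}-c^2\sum_C1_{C^2}+c$, where $C$ runs over the subgroups of order $c$. By \eqref{dist}, we get $(c^4-c^2T_c+cS_c)R(x)=0$. On $H^1(\ol D,\Sym^a\cH(b))$, the eigenvalues of $T_c$ and $S_c$ have absolute values at most $c+1$ and $1$. So this operator is invertible there, and $R(x)$ is constant.
\end{proof}

\subsection{Modular symbols}
Let $W$ be the module of $\GL_2$-equivariant maps $\Sym^w(\Z_p^2\otimes\Z_p^3)\to\Sym^k\Z_p^2\otimes\det^j$. It is a representation of $\GL_3$ defined over $\Z[1/w!]$. Each $\xi\in W$ gives a map from $\Sym^{\leq w}(\cH\otimes\Z_p^3)$ to $\Sym^k\cH(j)$ through the part of degree $w$.

Let $\cL$ be the set of pairs $(L,a)$, where $L\subset\Q^3$ is a lattice with $L\otimes\Z_p=\Z_p^3$ and $a\in L/NL$ has order $N$. Let $\St$ be the Steinberg module of $\Q^3$, generated by the symbols $[v]=[v_1,v_2,v_3]$. Put
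$$
\cM=(\St\otimes\Z_p[\cL]\otimes W)_{\GL_3(\Z_{(p)})}.
$$
The group acts transitively on $\cL$ with stabilizer $\Gamma\cong\Gamma_1(N)\subset\GL_3(\Z)$, so $\cM=(\St\otimes W)_\Gamma$. For $w=0$, the symbol $[u_1:u_2:u_3]$ is $[v]\otimes(L,\sum u_iv_i)$, with $v$ a basis of $L$. The operator $T_{q,i}$ replaces $(L,a)$ by the sum of the $(L',a)$ with $L\subset L'\subset q^{-1}L$ and $[L':L]=q^i$.

There is a boundary map from $\St$ to the sum of the Steinberg modules of all planes in $\Q^3$ and of all quotients of $\Q^3$ by lines. It sends $[v]$ to the cyclic sum of $[v_2,v_3]$ and $[v_2,v_3]\bmod v_1$. We define $\cS$ as the kernel of the map it induces on $\cM$.

Fix $(L,a)$ and $\xi$. A \emph{frame} is a basis $v$ of $\Z_{(p)}^3$ contained in $L$. Let $L_v$ be its span, and let $D_v(L,a)$ be the fibre of $\cE\otimes L_v\to\cE\otimes L$ over $P\otimes a$. Put
$$
\Theta(v)=\pr\,\xi\theta_v(D_v(L,a))\in H^2(\Q,V(3+j)).
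$$
Define $B(v_2,v_3)\in H^1(\Q,V(2+j))$ in the same way from the fibre of $\cE\otimes\langle v_2,v_3\rangle\to\cE\otimes L$. Let $m_1$ be the index of $\Z v_1$ in the image of $L$ in $\Q^3/(\Q v_2+\Q v_3)$, and define $m_2,m_3$ cyclically. Set
$$
\Theta^\flat(v)=\Theta(v)-\{m_1\}\cup B(v_2,v_3)-\{m_2\}\cup B(v_3,v_1)-\{m_3\}\cup B(v_1,v_2).
$$
The correction terms vanish if $v$ is a basis of $L$. They are the rank three counterpart of the symbols $(q,1-\zeta)$ studied in \cite{SW}.

\begin{prop}\label{varpi}
There is a unique homomorphism $\varpi:\cM\to H^2(\Z[\frac1{Np}],V(3+j))$ with $\varpi([v]\otimes(L,a)\otimes\xi)=\Theta^\flat(v)$ for all frames $v$.
\end{prop}

\begin{proof}
The function $\Theta^\flat$ is alternating and is unchanged by sign changes. By \eqref{dist} and \eqref{const}, $B$ is unchanged when a vector is multiplied by an integer $m$ prime to $p$, while
$$
\Theta(mv_1,v_2,v_3)=\Theta(v)+\{m\}\cup B(v_2,v_3).
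$$
Hence $\Theta^\flat$ is invariant under such scalings.

Put $v_{12}=v_1+v_2$. We claim that
\begin{equation}\label{rel}
\Theta^\flat(v_1,v_2,v_3)=\Theta^\flat(v_{12},v_2,v_3)+\Theta^\flat(v_1,v_{12},v_3).
\end{equation}
For $\Theta$ and for the terms with $m_3$, this follows from Proposition~\ref{three} and \eqref{const}. The terms with $m_1$ and $m_2$ on the left reappear on the right. The two remaining terms involve $B(v_3,v_{12})$ and $B(v_{12},v_3)$ with the same index, so they cancel.

By Bykovskii's theorem \cite{By}, $\St$ is presented by the bases of $L$, subject to alternation, sign changes and \eqref{rel}. So there is a unique $\varpi$ satisfying the formula for bases. Its values are defined over $\Z[1/Np]$.

For a general frame we argue as in Ash--Rudolph \cite{AR}, by induction on $\delta=[L:L_v]$. Choose $u\in L\setminus L_v$, and write $\delta u=\sum n_iv_i$. We may change each $n_i$ modulo $\delta$. Since $p\nmid\delta$, we can arrange that $|n_i|<\delta$ and that $n_i$ is either $0$ or prime to $p$. Scaling and \eqref{rel} give
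$$
\Theta^\flat(v)=\sum_{n_i\neq0}\Theta^\flat(v^{(i)}),
$$
where $v^{(i)}$ is $v$ with $v_i$ replaced by $u$. The same identity holds in $\St$, and $v^{(i)}$ is a frame of index $|n_i|<\delta$.
\end{proof}

\subsection{Admissible cycles}
Fix three primes $\ell_0,\ell_1,\ell_2$ which do not divide $2Np$ and are not $\pm1$ modulo $p$. They can be chosen outside any given finite set. The group $\cG=\prod_i\Z_{\ell_i}^\times$ has order prime to $p$, and it acts on torsion points by scaling.

A cycle in $\cE^d$ is \emph{balanced} if, for each coordinate, its average under the action of $\cG$ on that coordinate is zero. No point of a balanced cycle has a zero coordinate. A cycle in $\cE^3$ is \emph{admissible} if it is balanced and the coordinates of each of its points generate a group containing $P$. Let $\cJ$ be the span of the classes $\pr\,\xi\theta(\phi)$, for $\xi\in W$ and admissible cycles $\phi$ over $Y$. Here $\theta$ refers to the standard basis $v^0$ of $\Z^3$.

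Admissibility is preserved by push-forward from a cover. Let $\varphi:(E,P)\to(E',P')$ be an isogeny. If $P=\sum n_ix_i$ and $\hat\varphi y_i=x_i$, then $P'=\deg\varphi\cdot\sum n_iy_i$. So pullback by $\hat\varphi$ also preserves admissibility, and by \eqref{dist} it preserves $\theta$, up to the identification of coefficients. In particular, $\cJ$ is stable under the dual Hecke operators $T'(n)$ with $p\nmid n$.

\begin{prop}\label{descent}
We have $\cJ\subset\varpi(\cS)$. If $t$ is a polynomial in the $T_{q,i}$, with $q\nmid Np\ell_0\ell_1\ell_2$, which annihilates $\cS$, then $t^{\mathrm{Eis}}$ annihilates $\cJ$.
\end{prop}

\begin{proof}
Write $D(L,a)=D_{v^0}(L,a)$ for $L\supset\Z^3$. View a torsion point $x\in E^3$, together with $P$, as a homomorphism from the dual of the prime-to-$p$ Tate module to $(\Q/\Z)^3\oplus\frac1N\Z/\Z$. Let $H(x)$ be its image. The monodromy group of $Y$ is the full stabilizer of $P$, and two surjections from a free profinite module onto a finite module differ by an automorphism. Hence $H(x)$ determines the component of $x$.

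The point $P$ lies in the span of the $x_i$ exactly when $H(x)$ injects into $(\Q/\Z)^3$. The finite subgroups with this property which surject onto the second factor are the groups
$$
H(L,a)=\{(h,s):h\equiv sa\bmod L\},\qquad (L,a)\in\cL,\ L\supset\Z^3 .
$$
Moreover $x\in D(L,a)$ if and only if $H(x)\subset H(L,a)$. By M\"obius inversion, an admissible cycle $\phi$ is the image of some $\tilde\phi\in\Z_p[\cL]$ under $(L,a)\mapsto D(L,a)$. This map is $\cG^3$-equivariant, so we may assume that the three averages of $\tilde\phi$ vanish. Put $\mu=[v^0]\otimes\tilde\phi\otimes\xi$.

The $i$th correction term in $\Theta^\flat(v^0)$ depends only on $m_i$ and on $D(L,a)\cap\{x_i=0\}$. It is invariant under the $i$th copy of $\cG$, so it vanishes on $\tilde\phi$. Thus $\varpi(\mu)=\pr\,\xi\theta(\phi)$.

Next consider the boundary term of $\mu$ at the $i$th coordinate plane or line. Let $U$ be the unipotent radical of its stabilizer, and let $s$ lie in the $i$th copy of $\cG$. The lattices $L$ and $sL$ have the same intersection with this subspace and the same image in the quotient. So they are locally conjugate under $U$. By strong approximation, some element of $U(\Z_{(p)})$ carries $(L,a)$ to $s(L,a)$ and is as close to $1$ at $p$ as we like. It acts trivially on the Steinberg module of the plane or quotient. The target of the boundary map is finitely generated over $\Z_p$, so the boundary terms of $(L,a)$ and $s(L,a)$ agree. Hence $\mu\in\cS$.

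Finally, the operators $T_{q,i}$ commute with $\cG^3$. The cycle attached to $T_{q,i}(L,a)$ is the preimage of the translate by $P\otimes a$ of a cycle in $E[q]\otimes L$. Regard points of $E[q]\otimes L$ as $2\times3$ matrices. Those of rank $0,1,2$ have multiplicities
$$
(q^2+q+1,\,1,\,0),\qquad(q^2+q+1,\,q+1,\,1),\qquad(1,1,1)
$$
for $i=1,2,3$. For $T_q$ and $S_q$ the multiplicities are $(q+1,1,0)$ and $(1,1,1)$. Since \eqref{dist} applies to balanced cycles without exception, $\varpi(t\mu)=t^{\mathrm{Eis}}\varpi(\mu)$ for every polynomial $t$ in these operators.
\end{proof}

\section{Cyclotomic units and cohomology of modular curves}\label{sec:3}

In this section and the next, we extend scalars to the Witt vectors $\cO$ of $\F=\ol\F_p$. Let $\Omega$ be the set of primes dividing $Np\ell_0\ell_1\ell_2$. For a character $\lambda$ of order prime to $p$, let $\epsilon_\lambda$ be the idempotent of the local factor of $\cO[(\Z/n\Z)^\times]$ on which $[s]\equiv\lambda(s)$.

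Let $\T$ be the algebra generated by the $T'(n)$ on $V$. It is already generated by those with $p\nmid n$. Indeed, otherwise there would be a non-zero mod $p$ form of weight $k+2<p$ killed by the theta operator, contrary to \cite{Kz}. So $\cJ$ is a $\T$-module. Fix a maximal ideal $\m$ of $\T$, and put $\ol V=V/\m V$.

\subsection{Choice of characters}
Put $N'=N$ if $k=0$, and $N'=Np$ otherwise. Multiplying by the $k$th power of the point of order $p$ and taking the trace gives a Hecke equivariant surjection
$$
H^1(\ol Y_1(N'),\F_p)\to H^1(\ol Y,\Sym^k\cH/p).
$$
Let $\m'$ be the maximal ideal of level $N'$ corresponding to $\m$. Let $V'$ and $\T'$ be the localizations at $\m'$ of $H^1(\ol Y_1(N'),\cO)$ and its Hecke algebra.

Since $k+2\leq p-1$, the multiplicity one theorem \cite[Theorem~9.2]{Ed} shows that $V'/\m'V'$ has dimension two. Therefore it equals $\ol V$, and the two eigenspaces of complex conjugation on $V'$ are free of rank one over $\T'$. We identify $V'$ with a localization of homology relative to the cusps. The intersection pairing twisted by the Atkin--Lehner involution $\iota$ is a perfect $\T'$-balanced pairing between the two eigenspaces. In particular $\T'$ is Gorenstein.

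Call a character $\lambda$ of $\cG$ \emph{good} if the following conditions hold.
\begin{enumerate}
\item[(a)] For all $i$, the $\lambda^{\pm1}\omega^i$-part of the class group of the field cut out by this character is zero.
\item[(b)] For each $q\in\Omega$, the restriction of $\lambda$ to $G_{\Q_q}$ is not a power of $\omega$.
\item[(c)] The element $1-\lambda(p)T'(p)$ is a unit in $\T'$. So is the Euler factor at each $q\in\Omega$ of $\sum\lambda\omega^{j+1}(n)T'(n)n^{-1}$.
\end{enumerate}
All but finitely many characters are good. For (a), this is Friedman's theorem \cite{Fr} that the $p$-part of the class number of $\Q(\mu_{p(\ell_0\ell_1\ell_2)^r})$ is bounded as $r\to\infty$. Conditions (b) and (c) exclude finitely many local characters, and restriction to $G_{\Q_q}$ is finite-to-one on the characters of $\cG$.

For a primitive character $\eta$ of conductor $n$, put $\delta_\eta=\sum_b\eta^{-1}(b)\{\infty,b/n\}\in V'$. The use of $\SL_2(\Z[1/\ell_0])$ in the next proof follows an idea of Kim--Sun \cite{KS}.

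\begin{prop}\label{chars}
There are characters $\chi,\psi$ of $\cG$ with the following properties.
\begin{enumerate}
\item $\chi$ is even, ramified at $\ell_1$ and unramified at $\ell_2$.
\item $\psi(-1)=(-1)^j$, and $\psi$ is ramified at $\ell_2$ and unramified at $\ell_1$.
\item $\chi$, $\psi$ and $\psi/\chi$ are good.
\item $\delta_{\chi\omega^{j+1}}$ and $\delta_\psi$ generate the two eigenspaces of $V'$ over $\T'$.
\end{enumerate}
\end{prop}

\begin{proof}
Reduction modulo $\m'$ gives a non-zero $\F$-valued eigensymbol $\Phi$ of each sign. An element generates an eigenspace if and only if the corresponding $\Phi$ does not kill it. Write $\Phi_\nu\{r,s\}=\sum_b\nu^{-1}(b)\Phi\{r+b/n,s+b/n\}$ for the twist by a character $\nu$ of conductor $n$. All twists are non-Eisenstein.

\emph{Twists at a prime $q\neq p$.} Let $\Psi\neq0$ be a non-Eisenstein eigensymbol of level prime to $q\in\{\ell_1,\ell_2\}$. Its $q+1$ translates $\Psi_b$, $b\in\mathbb P^1(\F_q)$, are permuted through $\SL_2(\F_q)$. For $b\in\F_q$ they are given by $\Psi_b\{r,s\}=\Psi\{\frac{r+b}q,\frac{s+b}q\}$. By Ihara's lemma \cite[Theorem~4.1]{Ri2}, they are not all equal. The Steinberg representation of $\SL_2(\F_q)$ is irreducible over $\F$, so there is no non-trivial relation $\sum c_b\Psi_b=0$ with $\sum c_b=0$.

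Let $\nu\neq1$ have $q$-power conductor. Twisting $\Psi_\nu$ by $\nu^{-1}$ gives a unit multiple of $\Psi_0-q^{-1}\sum_{b\in\F_q}\Psi_b$, evaluated at $\{qr,qs\}$. Hence $\Psi_\nu\neq0$.

\emph{The twist by $\omega^{j+1}$.} If $k=0$, the argument with the Steinberg representation applies with $q=p$ and $c_b=b^{p-2-j}$. Suppose $k>0$. Then $\Phi$ factors through homology with coefficients in $\Sym^k\cH/p$. So the translates $\Phi_b$ span a non-zero quotient of $\bigoplus_l(\F_p^2/l)^{\otimes k}$, where $l$ runs over the lines. This module is the space of functions on $\F_p^2\setminus\{0\}$ homogeneous of degree $k$. Its only proper non-zero $\SL_2(\F_p)$-submodule is the space of homogeneous polynomials of degree $k$. The twist corresponds to a function with values $\pm b^{p-2-j}$ at $(b,1)$, which lies outside this submodule because $p-2-j>k$. So $\Phi_{\omega^{j+1}}\neq0$.

\emph{A further twist at $\ell_0$.} Let $\Psi\neq0$ be an even non-Eisenstein eigensymbol for $\Gamma_0(n)$ with a character, where $\ell_0\nmid n$. We claim that $\Psi(\delta_\lambda)\neq0$ for some even $\lambda$ of $\ell_0$-power conductor. Suppose not. The Hecke relation at $\ell_0$ and Fourier inversion then give $\Psi\{\infty,x\}=0$ for all $x\in\Z[1/\ell_0]$.

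Let $G$ be the group of matrices in $\SL_2(\Z[1/\ell_0])$ that are upper triangular modulo $n$. Every $h\in G$ is an element of $\Gamma_0(n)$ times an upper triangular matrix, so $\Psi\{h\infty,h0\}=0$. By Vaserstein's theorem \cite{Va}, the stabilizers of $\infty$ and $0$ in $G$ generate a group containing $\Gamma_1(n)$. Hence $\Psi\{\infty,h\infty\}=0$ for all $h\in\Gamma_1(n)$. Thus $\Psi$ is a boundary symbol, which is a contradiction.

Apply the claim to $\Phi_{\omega^{j+1}\nu}$, for $\Phi$ of sign $(-1)^{j+1}$ and all even $\nu\neq1$ of $\ell_1$-power conductor. We get infinitely many $\chi$ satisfying (1) and (4), and we choose a good one. Then apply the claim to $\Phi_\nu$, for $\Phi$ and $\nu\neq1$ of sign $(-1)^j$ and $\nu$ of $\ell_2$-power conductor. We get infinitely many $\psi$, and all but finitely many satisfy (3).
\end{proof}

Fix such characters, with conductors $m$ and $A$ respectively. Fix a multiple $M$ of $NmA$ whose prime divisors are the elements of $\Omega\setminus\{p\}$. From now on, $\ell$ is either $1$ or a prime outside $\Omega$ with
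\begin{equation}\label{ell}
\ell\equiv1\bmod Nmp,\qquad\psi(\ell)\neq1 .
\end{equation}
Let $(e_1,e_2)$ be the universal basis of $\cE[M\ell]$ over $Y(M\ell)$. The Weil pairing makes $\zeta_{M\ell}$ a function on this curve. Let $C_\ell$ be the module generated by the conjugates of $\epsilon_\chi(1-\zeta_{m\ell})$.

\subsection{Cyclotomic units}
The next proposition replaces a constant unit by Eisenstein classes. That cyclotomic elements are residues of products of Eisenstein classes is familiar from \cite{HK,FK}.

\begin{prop}\label{units}
Let $u\in C_\ell$ and $\mathscr E=\epsilon_{\psi/\chi}\Eis^j(e_1)$. Then $u\cup\mathscr E$ is the part of bidegree $(j,0)$ of $\theta(\phi)$, for a balanced cycle $\phi$ in $\cE^2$ over $Y(M\ell)$. The coordinates of each point of $\phi$ generate a group containing $\cE[M\ell]$.
\end{prop}

\begin{proof}
Put $n=M\ell$, $G=\GL_2(\Z/n\Z)$ and $H=H^2(Y(n),\Sym^j\cH(2))$. The operators $T_q$, $q\nmid np$, act on $H$ through a nilpotent thickening of a finite $\cO$-algebra. So $H$ and its Hecke submodules decompose according to maximal ideals. Let $\n$ be the maximal ideal with $T_q\equiv q\chi(q)+q^{-j}\psi(q)$. By \eqref{dist}, $T_q\Eis^j(x)=q\Eis^j(x)+q^{-j}\Eis^j(qx)$. Also $T_q$ moves constants by $\sigma_q$. Hence $u\cup\mathscr E\in H_\n$.

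We first check that no cusp form belongs to $\n$. Such a form would have weight $j+2$, level prime to $p$ and residual characters $\psi$ and $\chi\omega^{j+1}$. It would be ordinary, by \cite[Theorem~2.6]{Ed}. Ribet's lemma \cite{Ri} gives a non-split extension of $\chi\omega^{j+1}$ by $\psi$, and ordinarity splits it at $p$. It is split at each $q|n$, because $H^1(\Q_q,\F(\psi\chi^{-1}\omega^{-j-1}))=0$ by (b) and \eqref{ell}. So it is unramified everywhere, contrary to (a).

Since $\psi\neq\chi$, the ideal $\n$ does not occur in $H^0$ of the curve either. Therefore the residue map at the cusps is injective on $H_\n$.

We describe this map using the Tate curve, with $e_1=\mathsf q^{1/n}$ and $e_2=\zeta_n$. For $\alpha\in H$ and $h\in G$, let $\partial\alpha(h)\in H^1(\Q(\mu_n),\cO(1))$ be the residue of $h^*\alpha$, taken through the monodromy coinvariants $\Sym^j\cH\to\Z_p$. The function $F=\partial\alpha$ satisfies
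\begin{equation}\label{equiv}
F\big(h\left(\begin{smallmatrix}1&b\\0&d\end{smallmatrix}\right)\big)=\sigma_dF(h).
\end{equation}
The two kinds of $q$-isogeny of the Tate curve show that $T_q$ acts by
$$
F(h)\mapsto q\sigma_qF(h)+q^{-j}F\big(h\left(\begin{smallmatrix}q&0\\0&1\end{smallmatrix}\right)\big).
$$
Say that $F$ has type $(\lambda,\lambda')$ if it lies in the $\epsilon_\lambda$-part for right translation by the matrices $\operatorname{diag}(s,1)$, and its values lie in the $\epsilon_{\lambda'}$-part. Type $(\psi,\chi)$ belongs to $\n$, and type $(\chi,\psi)$ does not.

The image of $\Eis^j(\mathsf q^{a/n}\zeta_n^b)$ in these coinvariants has valuation a fixed unit times $B_{j+2}(a/n)$, for $0\leq a<n$ \cite{Ki}. By the product expansion and \eqref{moment}, its leading coefficient is $1-\zeta_n^b$ if $j=a=0$, and is trivial otherwise. The same description with $j=0$ applies to $g$.

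Let $\alpha=\sum\alpha_s[s]$ and $\beta=\sum\beta_t[t]$ lie in the $\epsilon_\psi$- and $\epsilon_\chi$-parts of $\cO[(\Z/n\Z)^\times]$. Consider the class
$$
\sum_{s,t}\alpha_s\beta_t\,\Eis^j(se_1)\cup g(te_2).
$$
Its residue is a sum of two terms. One has type $(\chi,\psi)$, and is zero if $j>0$. The other has type $(\psi,\chi)$ and is supported on upper triangular matrices, where up to a unit it equals
$$
\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)\mapsto\Big(\sum_s\alpha_sB_{j+2}(\langle sa/n\rangle)\Big)\cdot\beta(1-\zeta_n^d).
$$
Here $\langle\cdot\rangle$ is the fractional part. Now
$$
\sum_{s}\psi^{-1}(s)B_{j+2}(\langle s/n\rangle)=n^{-j-1}B_{j+2,\psi^{-1}}\prod_{q|n}(1-\psi^{-1}(q)q^{j+1}).
$$
The Bernoulli number is a unit by Kummer's congruence, (a) and the theorem of Mazur--Wiles \cite{MW}. The Euler factors are units by (b) and \eqref{ell}. So, as $\alpha$ varies, the first factor in the residue runs through the whole $\epsilon_\psi$-part of the functions of $a$.

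Let $Z$ be the module generated by these classes under $G$ and the $T_q$. We have shown that $\partial Z_\n$ contains every function satisfying \eqref{equiv} which has type $(\psi,\chi)$ and takes values in the module generated by the conjugates of $\epsilon_\chi(1-\zeta_n)$. That module contains $C_\ell$, since the Euler factors in the norm relation are units by (b). So $\partial(u\cup\mathscr E)\in\partial Z_\n$, and $u\cup\mathscr E\in Z$ by injectivity.

The generators of $Z$ come from cycles of the required kind, because $\psi$ and $\chi$ are non-trivial on $\cG$. The action of $G$ preserves this property, and so does $T_q$, by \eqref{dist}.
\end{proof}

\subsection{Beilinson--Kato classes}
For $a\in(\Z/A\Z)^\times$, let $\pi_a:Y(M\ell)\to Y\otimes\Q(\mu_{m\ell})$ be the map induced by $\tau\mapsto(\tau+a)/A$. It divides $\cE$ by the subgroup generated by $\frac{M\ell}A(e_1+ae_2)$, and takes for $P$ the image of $\frac{M\ell}Ne_2$. Use the contraction $x^j\otimes y^{k+j}\mapsto\langle x,y\rangle^jy^k$ given by the Weil pairing, and put
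$$
z_\ell=\epsilon_{\chi^{-1}}\sum_a\psi^{-1}(a)\,\pr\,\pi_{a*}\big(\Eis^j(e_1)\cup\Eis^{k+j}(e_2)\big)\in H^1(\Q(\mu_{m\ell}),V(2+j)).
$$
Let $X=\ol V(2+j)$, and let $z\in H^1(\Z[1/\Omega],X\otimes\chi)$ be the reduction of $z_1$.

\begin{prop}\label{kato}
\begin{enumerate}
\item For $u\in C_\ell$, the corestriction $\Cor(u\cup z_\ell)$ to $\Q$ lies in $\cJ$.
\item If $\ell\neq1$, the corestriction of $z_\ell$ to $\Q(\mu_m)$ reduces to $\det(1-\mathrm{Frob}_\ell\,|\,\ol V)\,z$.
\item The class $z$ is non-zero.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We have $\pi_a\circ\operatorname{diag}(s,t)=\langle t\rangle\sigma_{st}\circ\pi_{at/s}$. So replacing $(e_1,e_2)$ by $(se_1,te_2)$ changes $z_\ell$ by the operator $\psi(s/t)\langle t\rangle\sigma_{st}$. Hence $z_\ell$ is unchanged if we replace $\Eis^j(e_1)$ by $\mathscr E$. Since $\psi\chi\neq1$, it is also unchanged if we subtract from $\Eis^{k+j}(e_2)$ its $\cG$-average. Now apply Proposition~\ref{units} to $u\cup\mathscr E$. It exhibits $\Cor(u\cup z_\ell)$ as the trace of $\xi\theta$ of admissible cycles, transported by the isogenies defining the $\pi_a$.

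(2) The indicator function of the bases of $E[\ell]$ is $1_{E[\ell]^2}-\sum_C1_{C^2}+\ell\,1_{\{0\}}$. By \eqref{dist} and $\ell\equiv1\bmod Nmp$, the norm relation has Euler factor $2-T_\ell$ modulo $\m$. This is the stated determinant.

(3) Fix a primitive root $c$ modulo $p$ with $c\equiv1\bmod6M$. By \eqref{moment}, the contracted product in the definition of $z_1$ is, modulo $p$ and up to a unit, the trace over $(t_1,t_2)\in E[p]^2$ of
$$
{}_cg(p^{-1}e_1+t_1)\cup{}_cg(p^{-1}e_2+t_2)\otimes\langle t_1,t_2\rangle^jt_2^k .
$$
The locus where $(t_1,t_2)$ is a basis is $Y(Mp)$. If $j>0$, nothing else contributes. If $j=0$, the contribution of this locus is the whole trace multiplied by an Euler factor at $p$ \cite[Propositions~2.3, 2.4]{Ka}. So it suffices to show that this contribution is non-zero.

Put $\eta=\chi\omega^{j+1}$. By the construction in \cite[\S8.4]{Ka}, the contribution is a unit times the reduction, twisted by $\zeta_p^{\otimes(j+1)}$, of the $\eta^{-1}$-part of Kato's class
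$$
z'=\sum_a\psi^{-1}(a)\;{}_{c,c}z^{(p)}_{1,N',mp}(2,1,1,a(A),\Omega)\in H^1(\Q(\mu_{mp}),V'(1)).
$$
We use Kato's explicit reciprocity law and period formula \cite[Theorems~9.6 and 5.6]{Ka}. They say that $\exp^*z'$ is a weight two form defined over $\Q(\mu_{mp})$. They also say that the $\eta(-1)$-part of the period of $F=\sum_b\eta(b)\sigma_b\exp^*z'$ is
$$
\pm\,\varepsilon\,Z_\Omega(1)\,\delta_\psi,\qquad Z_\Omega(s)=\sum_{(n,\Omega)=1}\eta(n)T'(n)n^{-s}.
$$
The factor $\varepsilon$ comes from $c$. It is congruent modulo $\m'$ to $(c^2-c^{-j})(c^2-c^{-k-j})$, so it is a unit. Throughout we project to cuspidal parts.

Let $a_n$ be the $n$th Fourier coefficient at the rational cusp $0$, so that $a_1\circ T'(n)=a_n$. Let $h$ be the cusp form whose period has $\eta(-1)$-part $\delta_\psi$. Then $F=\pm\varepsilon Z_\Omega(1)h$. Birch's formula expresses twisted $L$-values as integrals over $\iota\delta_\eta$. It gives, for every Hecke operator $t$,
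\begin{equation}\label{birch}
\tau(\eta^{-1})\,a_1(tF)=(t\varepsilon'\delta_\psi)\cdot\iota\delta_\eta .
\end{equation}
Here $\tau(\eta^{-1})$ is the Gauss sum, and $\varepsilon'$ is $\pm\varepsilon$ times Euler factors, which are units by (c). By Proposition~\ref{chars}(4), the right side is a linear form in $t$ that generates $\Hom(\T',\cO)$. Take $t\in\T'$ whose reduction spans the socle of $\T'/p$. Then \eqref{birch} is a unit.

We now realize \eqref{birch} as a local Tate pairing. Let $K=\Q(\mu_{mp})\otimes\Q_p$, let $\p$ be the radical of its ring of integers, and let $J$ be the Jacobian of $X_1(N')$. For $s\in\p^{j+1}$, the point with parameter $s$ near the cusp $0$ defines $x_s\in J(K)$, with
$$
\log x_s=\sum_n\frac{s^n}n\,T'(n)a_1\equiv\Big(s+\frac{s^p}pT'(p)\Big)a_1\pmod{\p^{j+2}} .
$$
The term $s^p/p$ lies in $\p^{j+2}$ if $j>0$. If $j=0$, the map in brackets acts on the $\eta$-part of $\p/\p^2$ as $1-\chi(p)T'(p)$, which is a unit by (c).

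The $\eta$-part of the integers of $K$, tensored with $\cO$, is generated by $G_\eta=\sum_b\zeta_{mp}^b\otimes\eta^{-1}(b)$. This element lies in $\p^{j+1}$ and not in $\p^{j+2}$. By Nakayama's lemma, some $x$ in the $\m'$-part of $J(K)\otimes\cO$ has $\log x=G_\eta a_1$. By the definition of $\exp^*$, the Tate pairing of $tz'$ with $x$ is
$$
\Tr_{K/\Q_p}\big(G_\eta\,a_1(t\exp^*z')\big)=\tau(\eta^{-1})\,a_1(tF),
$$
which is a unit. On $V'/p$, the operator $t$ factors through $\ol V$. Hence the $\eta^{-1}$-part of $z'$ has non-zero image with coefficients in $\ol V(1)$.
\end{proof}

\section{Surjectivity of $\varpi$}\label{sec:4}

Theorem~\ref{A} follows from Proposition~\ref{descent} and the theorem below. For part (2), choose the $\ell_i$ different from the primes occurring in $t$.

\begin{thm}\label{gen}
We have $\Sha\subset\cJ$.
\end{thm}

\begin{proof}
Suppose not. Then the $\T$-module $\Sha/(\Sha\cap\cJ)$ has a simple quotient $\T/\m$. By Poitou--Tate duality, there is a non-zero, everywhere locally trivial class $b$ with values in the Pontryagin dual of $V(2+j)$, which is killed by $\m$ and orthogonal to $\Sha\cap\cJ$. By Lemma~\ref{inertia}, the constituents of this dual have no $G_{\Q_p}$-invariants. So $b$ is a class in $H^1(\Z[1/Np],X^*)$, and it is trivial at $p$. We use the notation of Section~\ref{sec:3} for this $\m$.

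\emph{Step 1: elements of $\Sha\cap\cJ$.} Let $\ell$ be $1$, or a prime satisfying \eqref{ell} such that $\mathrm{Frob}_\ell$ has no eigenvalue $1$ on $\ol V$. Put $u_1=\epsilon_\chi(1-\zeta_m)$. For $\ell\neq1$, put
$$
u_\ell=\epsilon_\chi\sum_{i=0}^{\ell-2}i\rho^i\,(1-\zeta_m\zeta_\ell),
$$
where $\rho$ generates $\Gal(\Q(\mu_{m\ell})/\Q(\mu_m))$. Modulo $p$, the element $u_\ell$ is the restriction of a class
$$
\kappa_\ell\in H^1(\Z[\tfrac1{\Omega\ell}],\F(\chi^{-1})(1)).
$$
Write $u=\kappa_1$. By Kolyvagin's lemma \cite[Proposition~2.4]{Ru}, $\kappa_\ell$ is ramified at $\ell$ if $u$ is non-trivial at $\ell$.

Let $w_\ell$ be the $\m$-component of $\Cor(u_\ell\cup z_\ell)$. It lies in $\cJ$ by Proposition~\ref{kato}(1). By (b), the module $\F(\chi^{-1})(1)$ has no local cohomology at the primes of $\Omega_0=\Omega\setminus\{p\}$. So $u_\ell$, and hence $w_\ell$, is trivial at these primes. The local $H^2$ of $V_\m(3+j)$ vanishes at $p$ by Lemma~\ref{inertia}, and at $\ell$ by assumption. Thus $w_\ell\in\Sha$, and $b$ is orthogonal to $w_\ell$.

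\emph{Step 2: the pairing with $b$.} Write $H^i_{\Omega'}$ for the cohomology of $\Z[1/\Omega\ell]$ with compact supports at the primes of $\Omega'$. We omit $\ell$ from the notation if $\ell=1$. The classes $u_\ell$ and $\kappa_\ell$ lift uniquely to $H^1_{\Omega_0}$, and $b$ lifts uniquely to $\tilde b\in H^1_{\{p,\ell\}}$.

The Poitou--Tate pairing of $b$ with $w_\ell$ is the invariant of $\tilde b\cup\Cor(u_\ell\cup z_\ell)\in H^3_{\Omega\cup\{\ell\}}$, formed with these lifts. It depends only on the reductions of $u_\ell$ and $z_\ell$. By the projection formula and Proposition~\ref{kato}(2), the class
$$
\tilde b\cup z\in H^2_{\{p,\ell\}}(\F(\chi))
$$
is therefore orthogonal to $\kappa_\ell$.

Take $\ell=1$ first. The group $H^2_{\{p\}}(\F(\chi))$ is dual to $H^1(\Z[1/\Omega],\F(\chi^{-1})(1))$. By (a) and (b), the latter is the $\chi$-part of the units modulo $p$, which has dimension one. It is spanned by $u$, since the index of the cyclotomic units equals the class number in each even eigenspace \cite{MW}. Hence $\tilde b\cup z=0$.

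Choose cocycles representing $b$ and $z$. We obtain a cochain $y$ with values in $\F(\chi)$, unramified outside $\Omega$ and compatible with the trivialization of $b$ at $p$, such that
\begin{equation}\label{y}
\sigma y(\sigma')-y(\sigma\sigma')+y(\sigma)=\langle b(\sigma),\sigma z(\sigma')\rangle .
\end{equation}

Now let $\ell\neq1$, with Frobenius $\sigma$. At $\ell$, the cocycle $b$ is the coboundary of $\beta=(\sigma-1)^{-1}b(\sigma)$. So $\tilde b\cup z$ is, up to sign, the image of the unramified local class $y-\beta\cup z\in H^1(\Q_\ell,\F)$. Its pairing with $\kappa_\ell$ is, up to sign, its value at $\sigma$ times the valuation of $\kappa_\ell$. If $u(\sigma)\neq0$, we conclude that
\begin{equation}\label{key}
y(\sigma)=\langle(\sigma-1)^{-1}b(\sigma),z(\sigma)\rangle .
\end{equation}
By Chebotarev's theorem, \eqref{key} holds for every $\sigma\in G_\Q$ such that
\begin{equation}\label{sigma}
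\sigma|_{\mu_{Nmp}}=1,\qquad\psi(\sigma)\neq1,\qquad\det(1-\sigma\,|\,\ol V)\neq0,\qquad u(\sigma)\neq0 .
\end{equation}

\emph{Step 3: a contradiction.} Let $L$ be the extension of $\Q^{\mathrm{ab}}$ cut out by $\ol V$, and put $\Delta=\Gal(L/\Q^{\mathrm{ab}})\subset\SL(\ol V)$. Since $\ol V$ is irreducible and two-dimensional, $\ol V^\Delta=0$. Either $\Delta$ has order prime to $p$, or it contains $-1$ by Dickson's theorem. In both cases $H^1(\Delta,\ol V)=0$. So $b$ and $z$ restrict to non-zero homomorphisms on $G_L$, by Proposition~\ref{kato}(3) in the case of $z$.

The restriction of $u$ to $G_L$ is also non-zero. Indeed, it is non-zero on $G_{\Q^{\mathrm{ab}}}$. It cannot factor through $\Delta$, because inertia at $\ell_1$ centralizes $\Delta$ and acts non-trivially on $\F(\chi^{-1})(1)$.

The group $\Delta$ is not a $p$-group, so it has an element without eigenvalue $1$. Lift this element to $G_{\Q^{\mathrm{ab}}}$. Multiply it by an element of inertia at $\ell_2$ on which $\psi$ is non-trivial, and then by a suitable element of $G_L$. The result is a $\sigma$ satisfying \eqref{sigma}.

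The irreducible modules $X^*$ and $X\otimes\chi$ are not isomorphic, as only the second is ramified at $\ell_1$. So the values of $(b,z)$ on $G_L$ span $X^*\oplus(X\otimes\chi)$. Hence there are $h_1,h_2\in G_L$ with
$$
\langle b(h_1),z(h_2)\rangle-\langle b(h_2),z(h_1)\rangle\neq0 .
$$
Their commutator $h$ is killed by $b$, $z$ and $u$, while $y(h)\neq0$ by \eqref{y}. The element $\sigma h$ again satisfies \eqref{sigma}. Replacing $\sigma$ by $\sigma h$ fixes the right side of \eqref{key} and adds $y(h)$ to the left side. This is a contradiction.
\end{proof}

\section{Tate--Shafarevich groups of modular forms}\label{sec:5}

We now prove Theorem~\ref{B}. Put $k=\kappa-2$ and $j=n-\kappa-1$, and let $N\geq4$ be a multiple of $N_f$. Let $\cS_0$ be the group of cuspidal symbols defined over $\Z[1/w!]$. It is finitely generated, and $\cS=\cS_0\otimes\Z_p$ for every $p$ under consideration.

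The substitution in Theorem~\ref{A}(2) sends the Hecke polynomial $1-T_{q,1}x+qT_{q,2}x^2-q^3T_{q,3}x^3$ to
$$
(1-q^2x)(1-T_qx+qS_qx^2).
$$
Evaluating on $f$ gives a system of eigenvalues $t\mapsto t^{\mathrm{Eis}}(f)$. It is that of the isobaric sum of a character and a cuspidal representation of $\GL_2$.

\begin{lemma}\label{gl3}
This system does not occur in $\cS_0\otimes\mathbb C$.
\end{lemma}

\begin{proof}
Let $\ol Z$ be the Borel--Serre compactification of the locally symmetric space of $\Gamma$. Let $\partial$ be its boundary and $\partial_0$ the union of its minimal faces. With complex coefficients, the group of modular symbols is $H_2(\ol Z,\partial;W)$. The boundary map defining cuspidal symbols is the composite
$$
H_2(\ol Z,\partial;W)\to H_1(\partial;W)\to H_1(\partial,\partial_0;W).
$$
So a system occurring in $\cS_0\otimes\mathbb C$ occurs either in $H_1(\partial_0;W)$ or in the interior homology of $\ol Z$.

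In the first case it is a sum of three characters. In the second it occurs in the discrete spectrum of $\GL_3$, so it is cuspidal or comes from a one-dimensional representation. The classification theorem of Jacquet--Shalika \cite{JS} excludes all these possibilities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Lemma~\ref{gl3}, there is a polynomial $t$ with integer coefficients in finitely many $T_{q,i}$ which kills $\cS_0\otimes\Q$ and has $t^{\mathrm{Eis}}(f)\neq0$. After multiplying by an integer, it kills $\cS$ for every $p$ different from these $q$. The polynomial $t$ does not depend on $p$.

For almost all $\lambda$, the reduction of $T_\lambda$ is absolutely irreducible, and the correspondences that cut out $f$ are $\lambda$-integral. Then $T_\lambda(n)$ is a direct summand of $V(3+j)$ after extension of scalars. By Theorem~\ref{A}(2), its tame kernel is killed by $t^{\mathrm{Eis}}(f)$. This number is a $\lambda$-adic unit for almost all $\lambda$. So the tame kernel of $T_\lambda(n)$ vanishes for almost all $\lambda$.

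The group $H^2(\Q_p,T_\lambda(n))$ is zero by Lemma~\ref{inertia}. For $q|N$, the group $H^2(\Q_q,T_\lambda(n))$ is the module of coinvariants of $T_\lambda(n-1)$. It is killed by $\det(1-\sigma\,|\,T_\lambda(n-1))$, where $\sigma$ is a fixed lift of Frobenius. By local--global compatibility, this is an algebraic number independent of $\lambda$, and it is non-zero by weights. This proves that $H^2(\Z[1/Np],T_\lambda(n))=0$ for almost all $\lambda$. The same then holds for its subgroup $H^2(\Z[1/N_fp],T_\lambda(n))$.

The rational representation underlying $T_\lambda^\vee(1-n)$ has no local invariants. At $p$, its de Rham module equals its $\mathrm{Fil}^0$. So all the Bloch--Kato local conditions are zero, and $H^1_f(\Q,T_\lambda^\vee(1-n))$ is the Poitou--Tate dual of the tame kernel. It therefore vanishes for almost all $\lambda$.

For every $\lambda$, the $\lambda$-part of the Tate--Shafarevich group of the Tate dual is the quotient of this Selmer group by its divisible part. It is finite, and by \cite{Fl} it is dual to the $\lambda$-part of the Tate--Shafarevich group of $T_\lambda(n)$. Since almost all of these groups are zero, both Tate--Shafarevich groups are finite.
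\end{proof}

\end{document}
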